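\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rigidity and Flexibility of Polyconvex Equilibria]{Rigidity and Flexibility of Equilibria in Polyconvex Elasticity: Sharp Sobolev Thresholds and the Failure of Partial Regularity for Stationary Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

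\begin{abstract}
In this article we determine how much Sobolev regularity is needed to exclude irregular Lipschitz equilibria of strongly polyconvex energies. In every dimension $n\geq 2$ we construct such an energy and a Lipschitz map $u$ which is stationary under both outer and inner variations, which satisfies $\nabla u\in W^{s,p}$ whenever $sp<n-1$, and whose singular set has positive measure. Hence partial regularity fails for stationary points, and Allard's theorem does not extend to uniformly convex anisotropic integrands in high codimension. The exponent is optimal: if $sp>n-1$, every Lipschitz critical point of a strongly quasiconvex energy is partially regular. For the Dirichlet problem with affine data we show that the threshold between non-uniqueness and uniqueness is $sp=1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

In this article we study whether \emph{higher Sobolev regularity} removes the irregular solutions of the equilibrium equations of nonlinear elasticity. We consider energies
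\begin{align*}
\mathcal{E}(u)=\int_\Omega F(\nabla u)\,dx,\qquad u:\Omega\subset\R^n\to\R^m .
\end{align*}

In models of shape-memory alloys $F$ has several wells, and stress-free deformations solve an inclusion $\nabla u\in K$. Such inclusions can be \emph{rigid} for $\nabla u\in BV$ \cite{DM95} and yet very \emph{flexible} for $\nabla u\in L^\infty$. R\"uland, Zillinger and Zwicknagl \cite{RZZ} asked where the transition takes place, with a view to using regularity as a selection mechanism. For affine Dirichlet data in the interior of the lamination convex hull $K^{lc}$ they constructed solutions with $\nabla u\in W^{s,p}$ for small $sp>0$; see also \cite{RTZ,DPR}.\\

The same question arises for the energies of Ball's existence theory \cite{Ba}, for which one expects the strongest rigidity. Let $M(\xi)$ denote the vector of all $2\times2$ minors of $\xi\in\R^{m\times n}$. We call $F$ \emph{strongly polyconvex} if
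\begin{align*}
F(\xi)=\nu|\xi|^2+G(\xi,M(\xi))\quad\mbox{with $\nu>0$ and $G$ smooth and convex.}
\end{align*}
Such an $F$ is \emph{strongly quasiconvex}, by which we mean that it is smooth and that
\begin{align}
\label{eq:qc}
\int_{\R^n}\big(F(A+\nabla\varphi)-F(A)\big)\,dx\geq\nu\int_{\R^n}|\nabla\varphi|^2\,dx
\end{align}
for all $A$ and all compactly supported Lipschitz maps $\varphi$. A Lipschitz map $u$ is a \emph{critical point} if
\begin{align}
\label{eq:outer}
\dv DF(\nabla u)=0
\end{align}
in the sense of distributions. It is a \emph{stationary point} if it is also critical under inner variations, that is, if in addition
\begin{align}
\label{eq:inner}
\dv T(\nabla u)=0,\qquad T(\xi):=F(\xi)I-\xi^tDF(\xi).
\end{align}
Divergences are taken row by row. For smooth maps $\dv T(\nabla u)=-\nabla u^t\dv DF(\nabla u)$, so that \eqref{eq:inner} follows from \eqref{eq:outer}. We write $\Sing(u)$ for the set of points which have no neighbourhood on which $u$ is $C^1$.\\

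Here, too, there is a dichotomy. For strongly quasiconvex $F$ with bounded second derivatives, minimisers satisfy $|\Sing(u)|=0$ by Evans' theorem \cite{Ev}, and so do strong local minimisers \cite{KT}. In star-shaped domains, equilibria which are smooth up to the boundary and have affine boundary values are affine \cite{KS,Ta}. On the other hand, M\"uller and \v{S}ver\'ak \cite{MS} viewed \eqref{eq:outer} as a differential inclusion and used convex integration to construct nowhere $C^1$ critical points. Sz\'ekelyhidi \cite{Sz} did so for strongly polyconvex $F$; see \cite{LY} for a recent extension.

These constructions do not respect \eqref{eq:inner}, and it has been a central question whether stationarity restores partial regularity \cite{KMS,DDKT}. In geometric terms, this asks for an anisotropic version of Allard's theorem \cite{Al}. De Lellis, De Philippis, Kirchheim and Tione \cite{DDKT} showed that the $T_N$ configurations behind \cite{MS,Sz} do not exist for the system \eqref{eq:outer}, \eqref{eq:inner}, which points towards a positive answer. De Rosa and Tione \cite{DRT} proved partial regularity under a stronger ellipticity condition. The irregular examples of \cite{HT} are graphs with multiplicity, for integrands which change sign.

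\subsection{The main results}

We show that the answer is negative, and we locate the Sobolev regularity at which partial regularity is restored.

\begin{thm}
\label{thm:main}
Let $n\geq2$ and $\Omega=(-1,1)^n$.
\begin{itemize}
\item[(a)] There is $m\in\mathbb{N}$ with the following property. For every $\varepsilon>0$ there exist a strongly polyconvex $F:\R^{m\times n}\to\R$ with bounded second derivatives and a Lipschitz stationary point $u:\Omega\to\R^m$ such that
\begin{align*}
|\Sing(u)|\geq|\Omega|-\varepsilon,
\end{align*}
and $\nabla u\in W^{s,p}(\Omega)$ for all $s>0$, $p\in[1,\infty)$ with $sp<n-1$.
\item[(b)] Let $m$ be arbitrary and let $F$ be strongly quasiconvex. Let $u$ be a Lipschitz critical point with $\nabla u\in W^{s,p}(\Omega)$, where $s\in(0,1]$, $p\in[1,\infty)$ and $sp>n-1$. Then $u$ is smooth outside $\Sing(u)$, and $|\Sing(u)|=0$. More precisely, $\mathcal{H}^{n-sp}(\Sing(u))=0$ if $sp<n$, and $\Sing(u)=\emptyset$ otherwise.
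\end{itemize}
\end{thm}

\begin{cor}
\label{cor:geom}
For every $n\geq2$ there exist $m\in\mathbb{N}$, a norm $\Psi$ on $\Lambda_n\R^{n+m}$ which is smooth with $D^2(\Psi^2)>0$ away from the origin, and an $n$-dimensional Lipschitz graph of multiplicity one which is stationary for $\int\Psi(\tau)\,d\mathcal{H}^n$ and whose singular set has positive $\mathcal{H}^n$ measure. Here $\tau$ is the unit tangent $n$-vector.
\end{cor}

For the Dirichlet problem with affine data, which is the setting of \cite{RZZ}, the threshold does not depend on the dimension.

\begin{thm}
\label{thm:dir}
Let $n\geq2$ and let $B\subset\R^n$ be the open unit ball.
\begin{itemize}
\item[(a)] There exist $m\in\mathbb{N}$, a strongly polyconvex $F:\R^{m\times n}\to\R$ with bounded second derivatives, a compact set $K\not\ni0$ without rank-one connections, and $u\in W^{1,\infty}(\R^n;\R^m)\cap C^\infty(B;\R^m)$ such that
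\begin{align*}
\nabla u\in K\mbox{ in }B,\qquad u=0\mbox{ in }\R^n\setminus B,
\end{align*}
and $\nabla u\in W^{s,p}(\R^n)$ for all $s>0$, $p\in[1,\infty)$ with $sp<1$. The set $K\cup\{0\}$ consists of local minimisers of $F$. In particular $u$ is stress-free, i.e.\ $DF(\nabla u)=0$ a.e.
\item[(b)] Let $F$ be strongly quasiconvex and let $u$ be a Lipschitz critical point in $B$ with $u=Ax$ on $\p B$. If $\nabla u\in W^{s,p}(B)$ with $s\in(0,1]$, $p\in[1,\infty)$ and $sp>1$, then $u=Ax$ in $B$.
\end{itemize}
\end{thm}

We add some comments on these results.
\begin{itemize}
\item To our knowledge Theorem \ref{thm:main} (a) is the first counterexample to partial regularity for stationary points of a strongly polyconvex energy. For $n\geq3$ the map lies in $W^{2,p}$ for all $p<n-1$. So finite surface energy does not act as a selection mechanism here, and for $n\geq4$ neither does $W^{2,2}$ regularity.
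\item The exponent $n-1$ reflects the fact that defects are at least one-dimensional. Our example consists of thin straight tubes. Conversely, Proposition \ref{prop:eps} shows that a stationary point cannot deviate from an affine map only on a set of small one-dimensional content.
\item In Theorem \ref{thm:dir} (a) we have $K^{lc}=K$, so that the framework of \cite{RZZ} does not apply. None of our constructions uses laminates, which is why they do not conflict with \cite{DDKT}.
\item We first construct the map and then the integrand, as in the examples of singular minimisers for convex energies in \cite{Ne,SY,MoS}. Using minors to compensate for non-monotone stresses goes back to \cite{MS,Sz}. Absorbing very small errors into smooth coefficients is reminiscent of \cite{Si}. The main new ingredient is Proposition \ref{prop:sep}, by which additional components make such a compensation available on any compact parameter set. The rigidity statements build on the identity of Knops and Stuart \cite{KS} and on the commutator argument of \cite{CET}.
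\item The target dimension $m$ is large and we do not estimate it. The energies are not frame indifferent. We do not treat the endpoints $sp=n-1$ and $sp=1$. The map in Theorem \ref{thm:main} (a) is smooth on an open dense set, and we do not know whether nowhere $C^1$ stationary points exist.
\end{itemize}

\subsection{Outline of the article}

In Section \ref{sec:assume} we formulate two conditions under which a locally defined energy has a strongly polyconvex extension. Section \ref{sec:sep} contains the construction by which these conditions are achieved. Section \ref{sec:quant}, which is independent of the others, proves part (b) of Theorems \ref{thm:main} and \ref{thm:dir}. In Section \ref{sec:ex} we discuss two examples, the stress-free map of Theorem \ref{thm:dir} (a) and a single tube. In Section \ref{sec:cover} we combine infinitely many tubes and deduce Theorem \ref{thm:main} (a) and Corollary \ref{cor:geom}.

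\section{Assumptions on the Matrix Space Geometry}
\label{sec:assume}

\subsection{Assumptions on the local energy}

Let $S\subset\R^{m\times n}$ be compact. Let $F_0$ and $d$ be smooth in a neighbourhood of $S$, where $F_0$ is real-valued and $d$ takes values in the same space as $M$. We impose the following conditions.
\begin{itemize}
\item[(A1)] For all $\xi\in S$ and $\zeta\in\R^{m\times n}\setminus\{0\}$,
\begin{align*}
\tfrac12D^2F_0(\xi)[\zeta,\zeta]+d(\xi)\cdot M(\zeta)>0.
\end{align*}
\item[(A2)] For all distinct $\xi,\xi'\in S$,
\begin{align*}
F_0(\xi')-F_0(\xi)-DF_0(\xi):(\xi'-\xi)+d(\xi)\cdot M(\xi'-\xi)>0.
\end{align*}
\end{itemize}
For finite sets, (A2) is the condition used in \cite{Sz}.

We will repeatedly use Finsler's lemma: if a quadratic form is positive definite on the kernel of a non-negative quadratic form, then it becomes positive definite after adding a large multiple of the latter. For continuous families over a compact set one multiple serves for all parameters.

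\subsection{The extension result}

We begin with a convex extension lemma of a well-known type (c.f.\ \cite{Gh,MoS}).

\begin{lem}
\label{lem:conv}
Let $S\subset\R^N$ be compact and let $g$ be smooth near $S$. Assume that $D^2g>0$ on $S$ and that $g(Z')>g(Z)+Dg(Z)\cdot(Z'-Z)$ for all distinct $Z,Z'\in S$. Then there are $c>0$ and a smooth, convex, globally Lipschitz function $G_0$ such that $g=G_0+c|\cdot|^2$ near $S$.
\end{lem}

\begin{proof}
We use Taylor's formula near the diagonal and compactness away from it. This gives $c>0$ and a compact neighbourhood $S'$ of $S$ such that $g_0:=g-c|\cdot|^2$ satisfies $D^2g_0>0$ on $S'$ and
\begin{align*}
g_0(Z')\geq g_0(Z)+Dg_0(Z)\cdot(Z'-Z)\quad\mbox{for }Z,Z'\in S'.
\end{align*}
The supremum $H$ of the affine functions on the right, over $Z\in S'$, is convex and Lipschitz, and $H=g_0$ on $S'$. Let $H_\delta$ be its mollification. Let $\chi$ be a cut-off function supported in the interior of $S'$ with $\chi=1$ near $S$, and set $G_0:=\chi g_0+(1-\chi)H_\delta$. On the support of $\chi$ we have $G_0\to g_0$ in $C^2$ as $\delta\to0$, and elsewhere $G_0=H_\delta$. Hence $D^2G_0\geq0$ everywhere for small $\delta$.
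\end{proof}

\begin{prop}
\label{prop:ext}
Assume (A1) and (A2). Then there is a strongly polyconvex $F$ with bounded second derivatives such that $F=F_0$ in a neighbourhood of $S$.
\end{prop}

\begin{proof}
For $\xi\in S$ write $\hat\xi:=(\xi,M(\xi))$, and let $\hat S$ be the set of these points. Near $\hat S$ define
\begin{align*}
g(\xi,Z):=F_0(\xi)-d(\xi)\cdot(Z-M(\xi))+\Lambda|Z-M(\xi)|^2 .
\end{align*}
Since $M$ is quadratic, $M(\xi')-M(\xi)-DM(\xi)(\xi'-\xi)=M(\xi'-\xi)$. Therefore $g(\hat\xi')-g(\hat\xi)-Dg(\hat\xi)\cdot(\hat\xi'-\hat\xi)$ equals the left hand side of (A2), and this identity holds for all $\xi'$ near $S$. Letting $\xi'\to\xi$ and using (A1), we see that $D^2g(\hat\xi)$ is positive definite on the tangent space of the graph of $M$. By Finsler's lemma $D^2g>0$ on $\hat S$ for large $\Lambda$. Lemma \ref{lem:conv} now yields
\begin{align*}
F_0(\xi)=c|\xi|^2+G_0(\xi,M(\xi))+c|M(\xi)|^2\quad\mbox{near }S.
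\end{align*}

It remains to adjust the growth. Let $\vartheta$ be smooth, convex and Lipschitz with $\vartheta(Z)=|Z|^2$ on a large ball. Then $F_1(\xi):=G_0(\xi,M(\xi))+c\vartheta(M(\xi))\leq C(1+|\xi|^2)$. Let $\widetilde{\max}(a,b)$ be smooth, convex, non-decreasing in both variables, and equal to $\max(a,b)$ for $|a-b|\geq1$. Set
\begin{align*}
F(\xi):=c|\xi|^2+\widetilde{\max}\big(F_1(\xi),\,2C|\xi|^2-C'\big).
\end{align*}
This function is strongly polyconvex. If $C'$ is large, it equals $F_0$ near $S$. For large $|\xi|$ it is a quadratic polynomial.
\end{proof}

\section{The Separation Construction}
\label{sec:sep}

The conditions (A1), (A2) are easy to meet if each point of $S$ can be separated from all the others by a combination of minors. We now show that this can be arranged by adding components.

Let $Y$ be a Riemannian manifold. Let $V_1,\dots,V_n$ be smooth vector fields on $Y$ such that $V_1,V_2$ are linearly independent at every point, and let $N_1,\dots,N_n\in C^\infty(Y)$. For $\Phi:Y\to\R^m$ we denote by $\mathcal{D}\Phi$ the $m\times n$ matrix with columns $V_i\Phi+N_i\Phi$. The basic example is $\mathcal{D}=\nabla$. We abbreviate $\varrho(q,q'):=\min\{1,\dist(q,q')\}$.

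\begin{prop}
\label{prop:sep}
Let $Y_0\subset Y$ be compact. Then there exist $m\in\mathbb{N}$, $c>0$ and smooth, compactly supported functions $\Phi:Y\to\R^m$, $\omega:Y\to[0,1]$ and $d$, such that $\omega=1$ near $Y_0$ and $\Xi:=\mathcal{D}\Phi$ satisfies
\begin{align}
\label{eq:sep}
\begin{split}
d(q)\cdot M\big(\Xi(q')-\Xi(q)\big)&\geq c\,\omega(q)\varrho(q,q')^2,\\
d(q)\cdot M(\Xi(q))&\geq c\,\omega(q)
\end{split}
\end{align}
for all $q,q'\in Y$.
\end{prop}

\begin{proof}
\emph{Step 1: A model construction.} Let $k=\dim Y-2$ and $z=(y,\tau)\in\R^2\times\R^k$. Choose a non-increasing $\chi\in C_c^\infty([0,\infty))$ with $\chi(0)=1$, $\chi'(0)<0$, and $\psi\in C_c^\infty(\R^{2+k})$ with $\psi=1$ on the unit ball. Define $\R^2$-valued maps
\begin{align*}
\phi^0=\chi(|z|^2)\,y,\quad\phi^j=\epsilon\psi\,\tau_j\,y\ \ (1\leq j\leq k),\quad\phi^{k+1}=\tfrac{\epsilon}{2}\psi\,(y_1^2-y_2^2,\,2y_1y_2).
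\end{align*}
Let $A^a:=\nabla_y\phi^a\in\R^{2\times2}$, $A:=(A^0,\dots,A^{k+1})$ and $\cQ(A):=\sum_a\det A^a$. We have $A(0)=(I,0,\dots,0)$ and $A^0=\chi I+2\chi'y\otimes y$. Hence
\begin{align*}
\cQ(A(z)-A(0))=(1-\chi)\big(1-\chi-2\chi'|y|^2\big)+\sum_{a\geq1}\det A^a(z).
\end{align*}
The first term is at least $(1-\chi)^2$. The sum equals $\epsilon^2|z|^2$ on the unit ball and is $O(\epsilon^2)$ outside of it. Fixing $\epsilon$ small, we obtain
\begin{align}
\label{eq:model}
\cQ(A(z)-A(0))\geq c\min\{1,|z|^2\},\qquad\cQ(A(0))=1.
\end{align}
In particular $\cQ(DA(0)\zeta)\geq c|\zeta|^2$ for all $\zeta\in\R^{2+k}$.

\emph{Step 2: Stability.} Let $\|\tilde A-A\|_{C^1}\leq\eta$. If $|z|,|z'|\leq\rho_1$, then
\begin{align*}
|\tilde A(z')-\tilde A(z)-DA(0)(z'-z)|\leq C(\eta+\rho_1)|z'-z|.
\end{align*}
Thus $\cQ(\tilde A(z')-\tilde A(z))\geq\frac c2|z'-z|^2$ for small $\rho_1$ and $\eta$. If $|z'|\geq\rho_1$ and $|z|\leq\rho_2$, then \eqref{eq:model} gives $\cQ(\tilde A(z')-\tilde A(z))\geq c\rho_1^2-C(\eta+\rho_2)$. So for $\rho_2$ and $\eta$ small enough there is $c'>0$ such that
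\begin{align}
\label{eq:stable}
\cQ(\tilde A(z')-\tilde A(z))\geq c'\min\{1,|z'-z|^2\},\qquad\cQ(\tilde A(z))\geq c'
\end{align}
for $|z|\leq\rho_2$ and all $z'$.

\emph{Step 3: Transfer to $Y$.} Given $q_0\in Y_0$, choose a chart $z=(y,\tau)$ centred at $q_0$ with $V_i(q_0)=\p_{y_i}$ for $i=1,2$. Set $\Phi^a:=\delta\phi^a(z/\delta)$, extended by zero. For $i=1,2$ the $i$-th column of $\mathcal{D}\Phi^a$ at the point $\delta z$ is
\begin{align*}
(V_i(\delta z)\cdot\nabla)\phi^a(z)+\delta N_i(\delta z)\phi^a(z).
\end{align*}
As $\delta\to0$, this converges in $C^1$ to the $i$-th column of $A^a(z)$. Fix $\delta$ so small that Step 2 applies. Then \eqref{eq:stable} provides a sum of minors $\cQ_{q_0}$ for which both inequalities in \eqref{eq:sep} hold with $\omega=1$, for all $q$ in a neighbourhood of $q_0$ and all $q'\in Y$. For $q'$ outside the chart, the first inequality reduces to the second one.

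Finally, cover $Y_0$ by finitely many of these neighbourhoods, with centres $q_l$, and let $\Phi$ collect all the corresponding components. Take cut-off functions $\omega_l\geq0$ supported in these neighbourhoods such that $\omega:=\sum_l\omega_l\leq1$ and $\omega=1$ near $Y_0$. Define $d$ by $d(q)\cdot M(\xi):=\sum_l\omega_l(q)\cQ_{q_l}(\xi)$.
\end{proof}

\section{Quantitative Estimates and Rigidity}
\label{sec:quant}

Throughout this section $F$ is strongly quasiconvex and $u$ is a critical point with $|\nabla u|\leq L$. Unless stated otherwise, constants depend only on $F$, $L$ and the dimensions.

\subsection{A comparison map}

By \eqref{eq:qc}, the operator $\dv(D^2F(A)\nabla\,\cdot\,)$ satisfies the Legendre--Hadamard condition, uniformly for $|A|\leq L$. We use its standard linear theory \cite[Chapters 5 and 7]{GM}: the $W^{1,q}$ estimates in the interior and for the Dirichlet problem in a ball, and the interior Schauder estimates. There is $\eta_0>0$ such that the $W^{1,q}$ estimates for $q\in[\frac32,2n]$, and coercivity on $W^{1,2}_0$, persist under measurable perturbations of the coefficients of size $\eta_0$.

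\begin{lem}
\label{lem:comp}
There are $\kappa,C>0$ with the following property. Let $u$ be a critical point in $B_2$, let $|A|\leq L$, and set $\cS:=\{|\nabla u-A|>\kappa\}$. Then there is $h\in C^\infty(B_2;\R^m)$ such that
\begin{itemize}
\item[(i)] $\|\nabla h-A\|_{C^1(B_{3/2})}\leq C\|\nabla u-A\|_{L^2(B_2)}$,
\item[(ii)] $\int_{B_2}|\nabla u-\nabla h|^q\,dx\leq C|\cS\cap B_2|$ for $q\in\{\frac32,2\}$,
\item[(iii)] $\dv DF(\nabla h)=0$ in every open set in which $|\nabla h-A|\leq\kappa$.
\end{itemize}
In particular, $u$ is smooth in $B_2$ if $|\cS\cap B_2|=0$.
\end{lem}

\begin{proof}
Cut off the remainder in the second order Taylor expansion of $F$ at $A$ between the radii $\kappa$ and $2\kappa$. This gives a smooth $\tilde F$ with $\tilde F=F$ on $B_\kappa(A)$ and $|D^2\tilde F-D^2F(A)|\leq C\kappa$ everywhere. Fix $\kappa$ with $C\kappa\leq\eta_0$.

By strong monotonicity there is a unique $h\in u+W^{1,2}_0(B_2)$ with $\dv D\tilde F(\nabla h)=0$. Testing with $u-h$ gives $\|\nabla h-A\|_{L^2}\leq C\|\nabla u-A\|_{L^2}$. The interior $W^{1,2n}$ estimate for difference quotients of $h$ bounds $\nabla h-A$ locally in $C^{1/2}$. Schauder theory then gives smoothness and (i). Property (iii) is clear. Finally, $v:=u-h$ solves
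\begin{align*}
\dv(\mathbb{A}\nabla v)=\dv\big(D\tilde F(\nabla u)-DF(\nabla u)\big),\qquad\mathbb{A}:=\int_0^1D^2\tilde F(\nabla h+t\nabla v)\,dt .
\end{align*}
The field on the right is bounded and vanishes outside $\cS$, which proves (ii).
\end{proof}

\subsection{Stationarity above $sp=1$}

\begin{lem}
\label{lem:stat}
If $\nabla u\in W^{s,p}(\Omega)$ with $s\in(0,1]$ and $sp>1$, then $u$ is stationary.
\end{lem}

\begin{proof}
Here constants may also depend on $u$, $s$, $p$ and on a fixed $\Omega'\Subset\Omega$. Let $e_q(x,r)$ be the mean of $|\nabla u-(\nabla u)_{B_r(x)}|^q$ over $B_r(x)$, where $(\cdot)_B$ denotes the average. Apply Lemma \ref{lem:comp} in $B_r(x)$ with $A=(\nabla u)_{B_r(x)}$, and estimate $|\cS\cap B_r(x)|$ by Chebyshev's inequality. For $\theta\leq\frac12$ we obtain
\begin{align*}
e_2(x,\theta r)\leq C\theta^2e_2(x,r)+C\theta^{-n}e_p(x,r).
\end{align*}
By assumption $\int_{\Omega'}e_p(x,r)\,dx\leq Cr^{sp}$. Choose $\theta$ with $C\theta^2\leq\frac12\theta^{3/2}$ and iterate. With $\gamma:=\min\{sp,\frac32\}>1$ this yields
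\begin{align}
\label{eq:e2}
\int_{\Omega'}e_2(x,r)\,dx\leq Cr^{\gamma}\quad\mbox{for }r=\theta^kr_0,\ k\in\mathbb{N}.
\end{align}

Let $u_r$ be the mollification of $u$ at scale $r$ and $R_r:=DF(\nabla u_r)-(DF(\nabla u))_r$. Taylor expansion gives $|R_r(x)|\leq Ce_2(x,r)$. Moreover $\dv T(\nabla u_r)=-\nabla u_r^t\dv R_r$. Since $|\nabla^2u_r|\leq C/r$, for $X\in C_c^\infty(\Omega';\R^n)$ we infer from \eqref{eq:e2} that
\begin{align*}
\Big|\int T(\nabla u_r):\nabla X\,dx\Big|=\Big|\int R_r:\nabla(\nabla u_r\,X)\,dx\Big|\leq C_Xr^{\gamma-1}\to0 .
\end{align*}
This proves \eqref{eq:inner}.
\end{proof}

\subsection{A relative Knops--Stuart identity}

Let $u$ be stationary and let $h$ be a smooth critical point, both in $B_R$. Set $v:=u-h$ and
\begin{align*}
W&:=F(\nabla u)-F(\nabla h)-DF(\nabla h):\nabla v,\\
\Pi&:=DF(\nabla u)-DF(\nabla h),\qquad\Theta:=WI-\nabla v^t\,\Pi .
\end{align*}
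A direct computation shows that
\begin{align*}
\Theta=T(\nabla u)-T(\nabla h)+\nabla h^t\,\Pi+\nabla v^tDF(\nabla h)-\big(DF(\nabla h):\nabla v\big)I .
\end{align*}
The fields $T(\nabla u)$, $T(\nabla h)$, $\Pi$ and $DF(\nabla h)$ are divergence free. Hence, in distributions,
\begin{align}
\label{eq:divTheta}
(\dv\Theta)_j=\p_j\nabla h:\big(\Pi-D^2F(\nabla h)\nabla v\big).
\end{align}
We have $\tr\Theta=nW-\nabla v:\Pi$. Test \eqref{eq:divTheta} with $x$ and $\dv\Pi=0$ with $v-\bar v$, where $\bar v\in\R^m$ is arbitrary. For a.e.\ $r<R$ we obtain
\begin{align}
\label{eq:KS}
n\int_{B_r}W\,dx=\int_{\p B_r}\Big(rW-(\nabla v\,x-v+\bar v)\cdot\Pi\,\frac xr\Big)\,d\mathcal{H}^{n-1}-\int_{B_r}x\cdot\dv\Theta\,dx .
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:dir} (b)]
By Lemma \ref{lem:stat}, $u$ is stationary. We use \eqref{eq:KS} with $h=Ax$ and $\bar v=0$. Then $\dv\Theta=0$, $W=W_A(\nabla v)$ and $\Pi=DW_A(\nabla v)$, where
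\begin{align*}
W_A(\zeta):=F(A+\zeta)-F(A)-DF(A):\zeta .
\end{align*}
Since $sp>1$, the maps $x\mapsto\nabla v(rx)$ converge in $L^p(\p B)$ to the trace of $\nabla v$ as $r\to1$. As $v(r\,\cdot)\to0$ uniformly on $\p B$, the trace has the form $a(x)\otimes x$. Passing to the limit gives
\begin{align*}
n\int_BW_A(\nabla v)\,dx=\int_{\p B}\big(W_A(a\otimes x)-DW_A(a\otimes x):a\otimes x\big)\,d\mathcal{H}^{n-1}.
\end{align*}
The integrand on the right is at most $W_A(0)=0$, because $W_A$ is convex along rank-one lines. By \eqref{eq:qc} we conclude that $v=0$.
\end{proof}

\subsection{An $\varepsilon$-regularity result}

We say that $u$ is \emph{$\delta$-close to $A$ in $B_R(y)$} if $|\nabla u-A|\leq\delta$ a.e.\ in $B_R(y)$ outside a countable union of open balls whose radii sum to at most $\delta R$. We keep $\kappa$ and $\cS$ from Lemma \ref{lem:comp}, and we always assume $|A|\leq L$.

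\begin{lem}
\label{lem:decay}
If $u$ is stationary and $\delta$-close to $A$ in $B_2$, with $\delta$ small enough, then
\begin{align*}
|\cS\cap B_1|\leq C\delta^{1/2}|\cS\cap B_2| .
\end{align*}
\end{lem}

\begin{proof}
We have $\|\nabla u-A\|_{L^2(B_2)}\leq C\delta$. So the map $h$ from Lemma \ref{lem:comp} satisfies $\|\nabla h-A\|_{C^1(B_{3/2})}\leq C\delta\leq\kappa/2$, and it is a critical point in $B_{3/2}$. Let $v=u-h$.

The radii $r\in(1,\frac32)$ for which $\p B_r$ misses all exceptional balls form a set of measure at least $\frac14$. For almost all of them $|\nabla v|\leq C\delta$ a.e.\ on $\p B_r$. By Lemma \ref{lem:comp} (ii) we can choose such an $r$ for which \eqref{eq:KS} holds and
\begin{align}
\label{eq:sphere}
\int_{\p B_r}|\nabla v|^2\leq C\delta^{1/2}\int_{\p B_r}|\nabla v|^{3/2}\leq C\delta^{1/2}|\cS\cap B_2| .
\end{align}

Let $\bar v$ be the mean of $v$ on $\p B_r$. We have $|W|\leq C|\nabla v|^2$ and $|\Pi|\leq C|\nabla v|$, and \eqref{eq:divTheta} gives $|\dv\Theta|\leq C\delta|\nabla v|^2$. Hence \eqref{eq:KS} and the Poincar\'e inequality on the sphere imply
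\begin{align*}
\int_{B_r}W\leq C\int_{\p B_r}|\nabla v|^2+C\delta\int_{B_r}|\nabla v|^2 .
\end{align*}
For a lower bound, extend $v-\bar v$ to $|x|>r$ by $(2-|x|/r)_+\big(v(rx/|x|)-\bar v\big)$. The extension is Lipschitz, and its Dirichlet integral outside $B_r$ is at most $C\int_{\p B_r}|\nabla v|^2$. Since $|W-W_A(\nabla v)|\leq C\delta|\nabla v|^2$, \eqref{eq:qc} yields
\begin{align*}
\int_{B_r}W\geq(\nu-C\delta)\int_{B_r}|\nabla v|^2-C\int_{\p B_r}|\nabla v|^2 .
\end{align*}
Thus $\int_{B_r}|\nabla v|^2\leq C\int_{\p B_r}|\nabla v|^2$ for small $\delta$. As $|\nabla v|\geq\kappa/2$ on $\cS\cap B_1$, the claim follows from \eqref{eq:sphere}.
\end{proof}

\begin{prop}
\label{prop:eps}
There is $\delta>0$ such that every stationary point which is $\delta$-close to $A$ in $B_1$ is smooth in $B_{1/2}$.
\end{prop}

\begin{proof}
Let $B_{r_i}(x_i)$ be the exceptional balls. Let $\sigma$ be the measure with mass $r_i$ at $x_i$, and let $\lambda:=\delta^{1/2}$. Consider the open set
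\begin{align*}
O:=\{x:\ \sigma(B_\rho(x))>\lambda\rho\mbox{ for some }\rho>0\}.
\end{align*}
It contains every ball $B_{r_i/\lambda}(x_i)$. Hence, for $\delta\leq\kappa$, it contains $\cS\cap B_1$ up to a null set. By Vitali's lemma $O$ is covered by balls whose radii sum to at most $5\lambda$. So for small $\delta$ there is $R\in(\frac12,\frac34)$ with $\p B_R\cap O=\emptyset$. Set $O':=O\cap B_R$, and note that $\p O'\cap O=\emptyset$.

Take a Whitney covering of $O'$ by balls $B_{\rho_k}(y_k)$ with $\rho_k=\frac14\dist(y_k,\p O')$. The doubled balls lie in $O'$ and have bounded overlap. For each $k$ there is $z\notin O$ with $|z-y_k|=4\rho_k$. If $B_{r_i}(x_i)$ meets $B_{2\rho_k}(y_k)$, then
\begin{align*}
r_i/\lambda\leq|z-x_i|\leq6\rho_k+r_i .
\end{align*}
This implies $r_i\leq\rho_k$ and $x_i\in B_{8\rho_k}(z)$. The radii of all these balls therefore sum to at most $\sigma(B_{8\rho_k}(z))\leq8\lambda\rho_k$. In other words, $u$ is $4\lambda$-close to $A$ in $B_{2\rho_k}(y_k)$. Rescaling Lemma \ref{lem:decay} and summing over $k$, we get
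\begin{align*}
|\cS\cap O'|\leq C\lambda^{1/2}\sum_k|\cS\cap B_{2\rho_k}(y_k)|\leq C\lambda^{1/2}|\cS\cap O'| .
\end{align*}
For small $\delta$ this forces $|\cS\cap B_R|=|\cS\cap O'|=0$. By Lemma \ref{lem:comp}, $u$ is smooth in $B_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (b)]
By Lemma \ref{lem:comp}, $u$ is smooth wherever it is $C^1$. By Lemma \ref{lem:stat} it is stationary. Let $\mu$ be the finite measure with density $|\nabla^2u|^p$ if $s=1$, and with density $\int_\Omega|\nabla u(x)-\nabla u(y)|^p|x-y|^{-n-sp}\,dy$ if $s<1$. In the notation of Lemma \ref{lem:stat}, Poincar\'e's inequality reads
\begin{align}
\label{eq:poinc}
e_p(x,r)\leq Cr^{sp-n}\mu(B_r(x)).
\end{align}

Suppose that $\rho^{sp-n}\mu(B_\rho(x_0))\to0$ as $\rho\to0$. After rescaling we may assume that $x_0=0$ and $\mu(B_2)\leq\lambda^2$, with $\lambda\in(0,1)$ as small as we wish. Let $A:=(\nabla u)_{B_2}$. Consider a Lebesgue point $x\in B_1$ of $\nabla u$ with $\mu(B_r(x))\leq\lambda r$ for all $r\leq1$. Since $sp-n+1>0$, summing \eqref{eq:poinc} over dyadic radii gives $|\nabla u(x)-A|\leq C\lambda^{1/p}$, with $C$ depending on $n,s,p$. By Vitali's lemma, the points of $B_1$ at which the bound on $\mu$ fails are covered by balls whose radii sum to at most $5\lambda$. So Proposition \ref{prop:eps} applies, and $x_0\notin\Sing(u)$.

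If $sp\geq n$, the assumption on $x_0$ holds at every point. If $sp<n$, it holds $\mathcal{H}^{n-sp}$-a.e., by the usual density lemma for absolutely continuous measures.
\end{proof}

\section{Examples}
\label{sec:ex}

\subsection{A stress-free solution of the Dirichlet problem}
\label{sec:dir}

We seek a map which oscillates ever more rapidly towards $\p B$, but whose gradient stays on a compact smooth manifold. Such a manifold is provided by a hyperbolic automorphism of the torus.

\begin{proof}[Proof of Theorem \ref{thm:dir} (a)]
\emph{Step 1: The map.} Let $\mathsf{S}=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $e\in\R^2\setminus\{0\}$ satisfy $\mathsf{S}e=\lambda e$ with $\lambda>1$. Let $X$ be the compact quotient of $(\R^2/\Z^2)^n\times\R$ under the identification
\begin{align*}
(\theta_1,\dots,\theta_n,\sigma)\sim(\mathsf{S}\theta_1,\dots,\mathsf{S}\theta_n,\sigma+\log\lambda).
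\end{align*}
The vector fields $\p_\sigma$ and $\exp(\sigma)\,e\cdot\nabla_{\theta_i}$ are invariant under this identification. With $\ell(x):=1-|x|^2$ we define, on $Y:=X\times\R^n$,
\begin{align*}
V_i:=\exp(\sigma)\,e\cdot\nabla_{\theta_i}+\p_i\ell(x)\,\p_\sigma+\ell(x)\,\p_{x_i},\qquad N_i:=\p_i\ell(x).
\end{align*}
The $V_i$ are linearly independent at every point. Apply Proposition \ref{prop:sep} with $Y_0:=X\times\overline B$, and set $K:=\Xi(Y_0)$. By \eqref{eq:sep}, any two distinct points of $K\cup\{0\}$ differ by a matrix of rank at least two, and $0\notin K$.

For $x\in B$ let
\begin{align*}
q(x):=\big([x_1e,\dots,x_ne,\log\ell(x)],\,x\big)\in Y_0,\qquad u(x):=\ell(x)\,\Phi(q(x)),
\end{align*}
and let $u:=0$ outside $B$. At $q(x)$ we have $\exp(\sigma)=\ell(x)$, so that $\ell\,\p_iq=V_i(q)$. It follows that
\begin{align*}
\nabla u=\Xi(q)\in K,\qquad|\nabla^2u|\leq C/\ell\qquad\mbox{in }B .
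\end{align*}
In particular $u$ is Lipschitz on $\R^n$, and
\begin{align*}
|\nabla u(x+y)-\nabla u(x)|\leq C\min\{1,|y|/\dist(x,\p B)\}.
\end{align*}
Integrating, $\|\nabla u(\cdot+y)-\nabla u\|_{L^p}^p\leq C|y|\log(1/|y|)$ for $|y|\leq\frac12$. Hence $\nabla u\in W^{s,p}(\R^n)$ for all $sp<1$.

\emph{Step 2: The energy.} By \eqref{eq:sep}, $\Xi$ embeds a neighbourhood of $Y_0$ onto a submanifold $\Sigma$, and $d\cdot M(\zeta)>0$ for all non-zero tangent vectors $\zeta$ of $\Sigma$. Regard $d$ as a function on $\Sigma$ and extend it by the nearest point projection. Let $S:=K\cup\{0\}$ and
\begin{align*}
F_0(\xi):=\Lambda\dist^2(\xi,\Sigma)\mbox{ near }K,\qquad F_0(\xi):=|\xi|^2-\gamma,\ \ d:=0\mbox{ near }0,
\end{align*}
where $0<\gamma<c$ with $c$ from \eqref{eq:sep}.

For large $\Lambda$, (A1) holds by Finsler's lemma. For $\xi,\xi'\in K$, (A2) is the first inequality in \eqref{eq:sep}. For $\xi\in K$ and $\xi'=0$ its left hand side is at least $c-\gamma$. For $\xi=0$ and $\xi'\in K$ it equals $\gamma$. Proposition \ref{prop:ext} thus provides $F$. Since $F=F_0$ near $S$, all points of $S$ are local minimisers.
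\end{proof}

The extension of $u$ by zero is a critical point in $\R^n$, but it is not stationary, since $T(\nabla u)$ jumps from $0$ to $-\gamma I$ across $\p B$. By Theorem \ref{thm:dir} (b) and its proof, a compactly supported defect cannot avoid such a failure. For stationary examples we therefore turn to defects which extend through the whole domain.

\subsection{A tube}
\label{sec:tube}

We write $x=(x_1,x')\in\R\times\R^{n-1}$ and $r=|x'|$, and we identify $\C$ with $\R^2$ with its real scalar product. Let $\Gamma$ be the fundamental solution of $1-\Delta$ in $\R^{n-1}$. It is positive and radial, with negative radial derivative, and all its derivatives decay exponentially.

\begin{prop}
\label{prop:tube}
There exist $m_0\in\mathbb{N}$, a strongly polyconvex $F:\R^{m_0\times n}\to\R$ with bounded second derivatives, and a smooth critical point $U:\R^n\to\C\times\R^{m_0-2}$ such that
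\begin{itemize}
\item[(i)] $F(\xi)=\frac12|\xi|^2$ near $\xi=0$,
\item[(ii)] $U$ is $2\pi$-periodic in $x_1$, and $\nabla U$ vanishes nowhere,
\item[(iii)] $U(x)=(\Gamma(x')e^{ix_1},0)$ for large $|x'|$.
\end{itemize}
\end{prop}

\begin{proof}
We work on $Y:=(\R/2\pi\Z)\times\R^{n-1}$ with $\mathcal{D}=\nabla$.

\emph{Step 1: The map and the stress.} Choose a smooth, positive, radial function $\phi(x')$ with $\phi=\Gamma$ for $r\geq1$, with $\p_r\phi<0$ for $r>0$, and with $D^2\phi(0)<0$. The field $(\phi-\Delta\phi)\nabla\phi$ is radial and vanishes for $r\geq1$. It is therefore the gradient of a smooth radial function $\beta$ which vanishes for $r\geq1$. Let $\psi(x')$ be a cut-off function with $\psi=1$ near $\{r\leq1\}$. For $a=2,\dots,n$ define
\begin{align*}
U^1&:=\phi\,e^{ix_1},&P^1&:=(i\Delta\phi,\ \nabla\phi)\,e^{ix_1},\\
U^a&:=\psi\,x_a\,e^{ix_1},&P^a&:=(i\p_a\beta,\ \beta e_a)\,e^{ix_1}.
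\end{align*}
In each pair the first entry is the $x_1$-column, and the second one lists the $x'$-columns. Let $\Phi$, $\omega$, $d$ be given by Proposition \ref{prop:sep} for $Y_0:=\{r\leq1\}$. Set
\begin{align*}
U:=(U^1,\dots,U^n,\Phi),\qquad P:=(P^1,\dots,P^n,0),\qquad f:=\tfrac12|\nabla U^1|^2=\tfrac12(\phi^2+|\nabla\phi|^2).
\end{align*}

One checks directly that $\dv P=0$ and $P:\p_1\nabla U=0=\p_1f$. For $j\geq2$ we have
\begin{align*}
P^1:\p_j\nabla U^1=\Delta\phi\,\p_j\phi+\nabla\phi\cdot\nabla\p_j\phi=\p_jf-\p_j\beta,\qquad P^a:\p_j\nabla U^a=\delta_{aj}\p_a\beta .
\end{align*}
Consequently
\begin{align}
\label{eq:jet}
\p_jf=P:\p_j\nabla U\quad\mbox{for }j=1,\dots,n .
\end{align}
Moreover, $P=(\nabla U^1,0)$ for $r\geq1$.

\emph{Step 2: Separation.} The map $\nabla U^1=(i\phi,\nabla\phi)e^{ix_1}$ is a proper embedding of $Y$ into $\R^{2\times n}\setminus\{0\}$. Indeed, its first column determines $e^{ix_1}$ and $r$, its other columns then determine $x'$, and it is an immersion by the conditions on $\p_r\phi$ and $D^2\phi(0)$. The remaining components of $\nabla U$ have compact support in $Y$. They are thus smooth, compactly supported functions of $\nabla U^1$.

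Adjoin to $Y$ a point $\infty$ at which $\nabla U$, $P$, $f$ and $d$ vanish. Then $\Sigma:=\nabla U(Y)$ is a submanifold, $S:=\Sigma\cup\{0\}$ is compact, and for $q,q'\in Y\cup\{\infty\}$
\begin{align*}
|\zeta|\leq C|\nabla U^1(q')-\nabla U^1(q)|,\qquad\mbox{where }\zeta:=\nabla U(q')-\nabla U(q).
\end{align*}
Consider $E:=f(q')-f(q)-P(q):\zeta$. If $q\notin Y_0$, then
\begin{align*}
E=\tfrac12|\nabla U^1(q')-\nabla U^1(q)|^2\geq c|\zeta|^2 .
\end{align*}
If $q\in Y_0$, then \eqref{eq:jet} and boundedness give $|E|+|\zeta|^2\leq C\varrho(q,q')^2$, where $\varrho(q,\infty):=1$.

We extend $d$ by zero to the minors which do not belong to $\Phi$. By \eqref{eq:sep}, $d(q)\cdot M(\zeta)$ is always non-negative, and it is at least $c\varrho(q,q')^2$ for $q\in Y_0$. After multiplying $d$ by a large constant we therefore have
\begin{align}
\label{eq:tubesep}
f(q')-f(q)-P(q):\zeta+d(q)\cdot M(\zeta)\geq c|\zeta|^2\quad\mbox{for all }q,q'\in Y\cup\{\infty\}.
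\end{align}

\emph{Step 3: The energy.} The functions $f_*:=f-\frac12|\nabla U|^2$, $P_*:=P-\nabla U$ and $d$ have compact support in $Y$. Let $\omega_*\in C_c^\infty(Y;[0,1])$ equal one on their supports. For $\xi$ in a thin tubular neighbourhood of $\Sigma$, let $\nabla U(q)$ be the nearest point of $\Sigma$. Define $d(\xi):=d(q)$ and
\begin{align*}
F_0(\xi):=\tfrac12|\xi|^2+f_*(q)+P_*(q):(\xi-\nabla U(q))+\Lambda\,\omega_*(q)|\xi-\nabla U(q)|^2 .
\end{align*}
Outside a neighbourhood of a compact part of $\Sigma$ this reads $F_0=\frac12|\xi|^2$ and $d=0$. We use the same formulas in a small ball around $0$.

By \eqref{eq:jet} we have $\p_jf_*=P_*:\p_j\nabla U$. It follows that
\begin{align*}
F_0(\nabla U)=f,\qquad DF_0(\nabla U)=P .
\end{align*}
So \eqref{eq:tubesep} implies (A2). Letting $q'\to q$ in \eqref{eq:tubesep} shows that (A1) holds for vectors tangent to $\Sigma$. On the compact supports of $f_*$, $P_*$ and $d$, Finsler's lemma then gives (A1) for large $\Lambda$. At all other points of $S$ we have $d=0$ and $D^2F_0\geq I$. Proposition \ref{prop:ext} now provides $F$, and $\dv DF(\nabla U)=\dv P=0$.
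\end{proof}

\section{The Covering Construction}
\label{sec:cover}

\subsection{Combining infinitely many tubes}

We place thin copies of the tube along a dense family of parallel lines and cut off their exponentially small tails. The resulting error is smooth. We absorb it into the integrand by means of one further component, whose gradient records the position.

\begin{proof}[Proof of Theorem \ref{thm:main} (a)]
Let $F$, $U$, $m_0$ be as in Proposition \ref{prop:tube}, and let $m:=m_0+1$.

\emph{Step 1: The map.} Choose balls $B'_j=B_{\rho_j}(c_j)$, $j\geq1$, with pairwise disjoint closures in $(-1,1)^{n-1}$, with dense union, and with $\sum_j|B_j'|\leq\varepsilon/2$. This is achieved by running through a countable dense set and placing a sufficiently small ball at each point not yet contained in one of the closures.

Let $\chi$ be smooth with $\chi=1$ on $[0,\frac12]$, $\chi=0$ on $[\frac34,\infty)$ and $0\leq\chi\leq1$. For parameters $0<r_j\leq\min\{\rho_j,2^{-j}\}$, to be fixed below, set
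\begin{align*}
u_j(x):=r_j\,\chi\Big(\frac{|x'-c_j|}{\rho_j}\Big)\,U\Big(\frac{x_1}{r_j},\frac{x'-c_j}{r_j}\Big),\qquad u:=\sum_ju_j .
\end{align*}
The $u_j$ have disjoint supports. Hence $|\nabla u|\leq L$, with $L$ depending only on $U$ and $\chi$. For every integer $l\geq0$ we have $\|\nabla u_j\|_{W^{l,p}(\Omega)}\leq C_lr_j^{(n-1)/p-l}$. By interpolation,
\begin{align*}
\|\nabla u_j\|_{W^{s,p}(\Omega)}\leq Cr_j^{(n-1)/p-s}.
\end{align*}
This is summable if $sp<n-1$, which gives the claimed Sobolev regularity.

Let $x'\in(-1,1)^{n-1}\setminus\bigcup_jB_j'$. Every small ball around $x'$ meets infinitely many $B_j'$. Otherwise it would be covered by finitely many disjoint closed balls, and so be contained in one of them, which is impossible. Since $\rho_j\to0$, every such ball even contains some $B_j'$. Above $B_j'$ the gradient of $u$ vanishes on an open set, while on the axis $|\nabla u|\geq\min_{x_1}|\nabla U(x_1,0)|>0$. Hence
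\begin{align*}
\Sing(u)=\Omega\setminus\bigcup_j\big((-1,1)\times B_j'\big),\qquad|\Sing(u)|\geq|\Omega|-\varepsilon .
\end{align*}

\emph{Step 2: The error.} For $|x'-c_j|<\rho_j/2$ the map $u_j$ is a critical point of $F$. If $r_j$ is small, then for $|x'-c_j|\geq\rho_j/2$ we have $DF(\nabla u_j)=\nabla u_j$ and
\begin{align*}
u_j=(\varphi_je^{ix_1/r_j},0),\qquad\varphi_j(x'):=r_j\,\chi\Big(\frac{|x'-c_j|}{\rho_j}\Big)\,\Gamma\Big(\frac{x'-c_j}{r_j}\Big).
\end{align*}
Thus $\dv DF(\nabla u_j)=(g_je^{ix_1/r_j},0)$. Here $g_j$ is smooth, radial about $c_j$, and supported in the annulus $\rho_j/2\leq|x'-c_j|\leq3\rho_j/4$, where it equals $\Delta\varphi_j-r_j^{-2}\varphi_j$.

Let $H_j:=(ir_jg_je^{ix_1/r_j},0)\otimes e_1$. Let $b_j(x')$ be the function which is radial about $c_j$, vanishes outside $B_j'$, and satisfies $\nabla b_j=\varphi_j\nabla g_j$. Then
\begin{align}
\label{eq:error}
\dv\big(DF(\nabla u_j)+H_j\big)=0,\qquad\p_lH_j:\nabla u_j=\p_lb_j\quad(l=1,\dots,n).
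\end{align}
For $l=1$ both sides of the second identity vanish, and for $l\geq2$ both equal $\varphi_j\p_lg_j$.

By the exponential decay of $\Gamma$, the functions $H_j$ and $b_j$ tend to zero with all their derivatives as $r_j\to0$. Given $\eta>0$, we fix $r_j$ so small that
\begin{align*}
\|H_j\|_{C^{j+1}(\R^n)}+\|b_j\|_{C^{j+1}(\R^n)}\leq2^{-j}\eta .
\end{align*}
Then $H:=\sum_jH_j$ and $b:=\sum_jb_j$ are smooth, with $C^2$ norms at most $\eta$.

\emph{Step 3: An autonomous energy.} Let $J:=\diag(1-n,1,\dots,1)$ and $w(x):=\frac12x\cdot Jx$. The function $w$ is harmonic, and $x=J^{-1}\nabla w(x)$. Fix a cut-off function $\vartheta$ on $\R^{m_0\times n}\times\R^n=\R^{m\times n}$ which equals one near $\{|\xi|\leq L\}\times J\overline\Omega$. Define
\begin{align*}
\tilde F(\xi,\zeta):=F(\xi)+\tfrac12|\zeta|^2+\vartheta(\xi,\zeta)\big(H(J^{-1}\zeta):\xi-b(J^{-1}\zeta)\big).
\end{align*}
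The last term has compact support and $C^2$ norm at most $C\eta$, where $C$ does not depend on the $r_j$. For small $\eta$ it becomes convex after adding half of the quadratic part of $F(\xi)+\frac12|\zeta|^2$. So $\tilde F$ is strongly polyconvex, and its second derivatives are bounded.

Let $u^N$, $H^N$, $b^N$ denote the partial sums over $j\leq N$, and let $\tilde F_N$ be defined with $H^N$ and $b^N$. By \eqref{eq:error} and the disjointness of the balls, we have in $\Omega$
\begin{align*}
\p_\xi\tilde F_N(\nabla u^N,\nabla w)=DF(\nabla u^N)+H^N,\qquad\p_\zeta\tilde F_N(\nabla u^N,\nabla w)=\nabla w,
\end{align*}
and both fields are divergence free. Thus $(u^N,w)$ is a smooth critical point of $\tilde F_N$, and so it is stationary. As $N\to\infty$, $\tilde F_N-\tilde F\to0$ in $C^1$, and $\nabla u^N\to\nabla u$ boundedly and a.e. Both \eqref{eq:outer} and \eqref{eq:inner} pass to the limit. Hence $(u,w)$ is a stationary point of $\tilde F$. It has the same singular set and the same Sobolev regularity as $u$.
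\end{proof}

\subsection{Geometric integrands}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
Let $F=\nu|\xi|^2+G(\xi,M(\xi))$ and $u$ be as in Theorem \ref{thm:main} (a), with $\varepsilon<|\Omega|$. Let $\mathbf{m}(\xi)$ be the vector of the minors of all orders $\geq1$, with signs chosen so that $(1,\mathbf{m}(\nabla u))\in\Lambda_n\R^{n+m}$ is the tangent $n$-vector of the graph of $u$.

Write $Z=(\xi,Z_2,Z_3,\dots)$ for the variable of $\mathbf{m}$, ordered by degree, and set
\begin{align*}
\hat G(Z):=\nu|\xi|^2+G(\xi,Z_2)+\epsilon|Z-\mathbf{m}(\xi)|^2 .
\end{align*}
Then $F=\hat G\circ\mathbf{m}$. Fix a closed ball $\mathcal{B}$ which contains the range of $\mathbf{m}(\nabla u)$. For small $\epsilon$ we have $D^2\hat G>0$ on $\mathcal{B}$. For a large constant $C_0$ define
\begin{align*}
\Psi_0(\tau_0,Z):=|\tau_0|\big(\hat G(Z/\tau_0)+C_0\big),\qquad\tau(Z):=\frac{(1,Z)}{\hat G(Z)+C_0},\qquad S:=\{\pm\tau(Z):Z\in\mathcal{B}\}.
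\end{align*}
On $S$ we have $\Psi_0=1$ and $D^2(\Psi_0^2)>0$. Moreover, for $Z,Z'\in\mathcal{B}$,
\begin{align*}
D\Psi_0(\tau(Z))\cdot\tau(Z')=\frac{C_0+\hat G(Z)+D\hat G(Z)\cdot(Z'-Z)}{C_0+\hat G(Z')}\in(0,1],
\end{align*}
and the value $1$ is attained only for $Z=Z'$. Thus $D\Psi_0(\tau)\cdot\tau'<1$ for all distinct $\tau,\tau'\in S$, which means that $g=\Psi_0^2$ satisfies the assumptions of Lemma \ref{lem:conv}.

After symmetrising, we obtain a smooth, even, uniformly convex function $\tilde g$ with $\tilde g=\Psi_0^2$ near $S$. Let $\Psi$ be the norm with unit ball $\{\tilde g\leq1\}$. It is smooth with $D^2(\Psi^2)>0$ away from the origin, and $\Psi=\Psi_0$ in a conic neighbourhood of $S$.

By the area formula, the $\Psi$-energy of a graph whose gradient is uniformly close to the range of $\nabla u$ is the integral of $F+C_0$. Hence the first variation of the graph of $u$ along $(X,X')\in C_c^\infty(\Omega\times\R^m;\R^n\times\R^m)$ is
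\begin{align*}
\int_\Omega\Big(\big(T(\nabla u)+C_0I\big):\nabla[X(x,u(x))]+DF(\nabla u):\nabla[X'(x,u(x))]\Big)\,dx .
\end{align*}
It vanishes by \eqref{eq:outer} and \eqref{eq:inner}, which extend to compactly supported Lipschitz test functions. Finally, a Lipschitz graph is a $C^1$ submanifold near $(x,u(x))$ only if $x\notin\Sing(u)$. So the singular set of the graph has measure at least $|\Sing(u)|>0$.
\end{proof}

\begin{thebibliography}{DDKT}

\bibitem[Al]{Al} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem[Ba]{Ba} J.~M. Ball, \emph{Convexity conditions and existence theorems in nonlinear elasticity}, Arch. Ration. Mech. Anal. 63 (1977).

\bibitem[CET]{CET} P.~Constantin, W.~E, E.~S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).

\bibitem[DDKT]{DDKT} C.~De Lellis, G.~De Philippis, B.~Kirchheim, R.~Tione, \emph{Geometric measure theory and differential inclusions}, Ann. Fac. Sci. Toulouse Math. 30 (2021).

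\bibitem[DM]{DM95} G.~Dolzmann, S.~M\"uller, \emph{Microstructures with finite surface energy: the two-well problem}, Arch. Ration. Mech. Anal. 132 (1995).

\bibitem[DPR]{DPR} F.~Della Porta, A.~R\"uland, \emph{Convex integration solutions for the geometrically non-linear two-well problem with higher Sobolev regularity}, arXiv:1905.12521.

\bibitem[DRT]{DRT} A.~De Rosa, R.~Tione, \emph{Regularity for graphs with bounded anisotropic mean curvature}, Invent. Math. 230 (2022).

\bibitem[Ev]{Ev} L.~C. Evans, \emph{Quasiconvexity and partial regularity in the calculus of variations}, Arch. Ration. Mech. Anal. 95 (1986).

\bibitem[Gh]{Gh} M.~Ghomi, \emph{Strictly convex submanifolds and hypersurfaces of positive curvature}, J. Differential Geom. 57 (2001).

\bibitem[GM]{GM} M.~Giaquinta, L.~Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, 2012.

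\bibitem[HT]{HT} J.~Hirsch, R.~Tione, \emph{On the constancy theorem for anisotropic energies through differential inclusions}, Calc. Var. Partial Differential Equations 60 (2021).

\bibitem[KMS]{KMS} B.~Kirchheim, S.~M\"uller, V.~\v{S}ver\'ak, \emph{Studying nonlinear PDE by geometry in matrix space}, in: Geometric analysis and nonlinear partial differential equations, Springer, 2003.

\bibitem[KS]{KS} R.~J. Knops, C.~A. Stuart, \emph{Quasiconvexity and uniqueness of equilibrium solutions in nonlinear elasticity}, Arch. Ration. Mech. Anal. 86 (1984).

\bibitem[KT]{KT} J.~Kristensen, A.~Taheri, \emph{Partial regularity of strong local minimizers in the multi-dimensional calculus of variations}, Arch. Ration. Mech. Anal. 170 (2003).

\bibitem[LY]{LY} M.~Liao, B.~Yan, \emph{Divergence-form equations admitting nowhere $C^1$ Lipschitz weak solutions}, arXiv:2602.17012.

\bibitem[MoS]{MoS} C.~Mooney, O.~Savin, \emph{Some singular minimizers in low dimensions in the calculus of variations}, Arch. Ration. Mech. Anal. 221 (2016).

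\bibitem[MS]{MS} S.~M\"uller, V.~\v{S}ver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003).

\bibitem[Ne]{Ne} J.~Ne\v{c}as, \emph{Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity}, in: Theory of nonlinear operators, Akademie-Verlag, 1977.

\bibitem[RTZ]{RTZ} A.~R\"uland, J.~M. Taylor, C.~Zillinger, \emph{Convex integration arising in the modelling of shape-memory alloys: some remarks on rigidity, flexibility and some numerical implementations}, arXiv:1801.08503.

\bibitem[RZZ]{RZZ} A.~R\"uland, C.~Zillinger, B.~Zwicknagl, \emph{Higher Sobolev regularity of convex integration solutions in elasticity: the Dirichlet problem with affine data in $\mathrm{int}(K^{lc})$}, arXiv:1709.02880.

\bibitem[Si]{Si} L.~Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. 197 (2023).

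\bibitem[SY]{SY} V.~\v{S}ver\'ak, X.~Yan, \emph{A singular minimizer of a smooth strongly convex functional in three dimensions}, Calc. Var. Partial Differential Equations 10 (2000).

\bibitem[Sz]{Sz} L.~Sz\'ekelyhidi, Jr., \emph{The regularity of critical points of polyconvex functionals}, Arch. Ration. Mech. Anal. 172 (2004).

\bibitem[Ta]{Ta} A.~Taheri, \emph{Quasiconvexity and uniqueness of stationary points in the multi-dimensional calculus of variations}, Proc. Amer. Math. Soc. 131 (2003).

\end{thebibliography}

\end{document}
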